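\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[The proportion of small gaps between primes]{The order of magnitude of the proportion of small gaps between consecutive primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Write $p_n$ for the $n$-th prime and $\pi(x)$ for the number of primes up to $x$. Since the mean size of $p_{n+1}-p_n$ is $\log p_n$, the frequency of small gaps is measured by
\begin{equation}
P(x,\eta):=\frac1{\pi(x)}\#\{p_n\le x\,;\ p_{n+1}-p_n\le\eta\log p_n\}.
\end{equation}
Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{GPY} showed that $P(x,\eta)\gg_\eta1$ for every fixed $\eta>0$. For small $\eta$ and large $x$ their estimates read
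\begin{equation}\label{old}
e^{-c\eta^{-6}}\ll P(x,\eta)\ll\eta ,
\end{equation}
and on the Elliott--Halberstam conjecture they raised the lower bound to $\eta^5$.

Our principal result gives the exact order of magnitude under that conjecture.

\begin{theorem}\label{T1}
Assume the Elliott--Halberstam conjecture. For every fixed $0<\eta\le1$ and all $x\ge x_0(\eta)$ we have
\begin{equation}\label{main}
P(x,\eta)\asymp\eta ,
\end{equation}
with absolute implied constants. If $\eta$ is smaller than a suitable absolute constant, then
\begin{equation}\label{main2}
\tfrac34\eta\le\liminf_{x\to\infty}P(x,\eta)\le\limsup_{x\to\infty}P(x,\eta)\le2\eta .
\end{equation}
\end{theorem}

Without any hypothesis we replace the lower bound in \eqref{old} by a power of $\eta$, in a range which reaches down to bounded gaps.

\begin{theorem}\label{T2}
For all large $x$ and all $h$ with $246\le h\le\log x$,
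\begin{equation}\label{uncond}
\#\{p_n\le x\,;\ p_{n+1}-p_n\le h\}\gg\Bigl(\frac h{\log x}\Bigr)^{49}\pi(x).
\end{equation}
Also $\liminf_{x\to\infty}P(x,\eta)\gg\eta^{49}$ for $0<\eta\le1$. The implied constants are absolute.
\end{theorem}

The Poisson model, which Gallagher \cite{Ga} derived from the Hardy--Littlewood conjecture, predicts that $P(x,\eta)\to1-e^{-\eta}$. On the way to Theorem \ref{T1} we describe the pair correlation of the primes at the scale $\log x$ (Theorem \ref{T3} in \S4). It follows, still on the Elliott--Halberstam conjecture, that every limiting distribution of the normalized gaps has a derivative at the origin, and that this derivative is at least the predicted value $1$. We fall short in two respects: we cannot show that the derivative equals $1$, and we cannot remove the hypothesis from Theorem \ref{T1}.

The earlier lower bounds for small $\eta$ come from sieving $k$-tuples. A sieve which finds two primes in every admissible $k$-tuple concentrates on translates all of whose entries are almost prime, and so it leads to $\eta^{k-1}$. The conditional exponent $5$ of \cite{GPY} corresponds to $k=6$. Maynard \cite{M2} extended the positive proportion result to $p_{n+m}-p_n$. With his weights, Mastrostefano \cite{Ma} and Sono \cite{So} counted intervals containing a prescribed number of primes, and their estimates give a power of $\eta$ with a very large exponent. Theorem \ref{T2} is an adaptation of this known method, and its numerical input is due to Polymath \cite{Po}. The bound $246$ has recently been reduced by Stadlmann \cite{St} and others, and $158$, corresponding to $k=35$, has been announced \cite{SY}. These works should lower the exponent $49$ accordingly once they are made uniform in the tuple, but we have not checked this.

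On the Elliott--Halberstam conjecture, Maynard's value $k=5$ \cite{M1} would give $\eta^4$. On its generalization to convolutions, Polymath's value $k=3$ would give $\eta^2$. As is pointed out in \cite[\S5]{GPY}, reaching $\eta$ in this way would require $k=2$, and hence a proof of the twin prime conjecture from the same hypothesis. Lau \cite{La} has recently shown, on the Elliott--Halberstam conjecture, that a positive proportion of the normalized gaps lie in any given interval. His argument also exploits the parity of integers without small prime factors. It is indirect and does not give the size of the proportion.

Let us state the hypothesis and outline the proof. Put
\[
E(X,m):=\max_{(a,m)=1}\Bigl|\sum_{\substack{p\le X\\ p\equiv a\ (\mathrm{mod}\ m)}}\log p-\frac X{\phi(m)}\Bigr|.
\]
The Elliott--Halberstam conjecture asserts that
\begin{equation}\label{EH}
\sum_{m\le X^{\vartheta}}E(X,m)\ll_{\vartheta,A}\frac X{(\log X)^A}
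\end{equation}
for all $\vartheta<1$ and $A>0$. For $\vartheta<\frac12$ this is the Bombieri--Vinogradov theorem.

We do not sieve tuples in proving Theorem \ref{T1}. We show instead that, for each small shift $h\ne0$, the primes have nearly the same normalized correlation as a certain set of products $qp$ of a small prime and a large prime. That set can be made denser than the primes by any constant factor. It then has many elements in an average interval of length $\eta\log x$, so by Cauchy's inequality it has many close pairs. Therefore so do the primes. No lower bound for an individual shift is obtained, and there is no conflict with the parity obstruction.

The principle that a shortage of primes is balanced by an excess of products of two primes is that of Bombieri's asymptotic sieve \cite{Bo}; see Debouzy \cite{De} for products with a small factor. Tao \cite{Ta} discusses its use in both $n$ and $n+h$ under the generalized conjecture. The use of positivity goes back to Bombieri and Davenport \cite{BD}. In Goldston's form \cite{Go}, their method would also give the order $\eta$ if one assumed, in addition to \eqref{EH}, asymptotic formulas for the correlations of divisor sums of length $x^{1-\epsilon}$. Our point is that \eqref{EH} alone suffices. This is achieved by placing the small factors $q$ in many widely separated ranges. We prove the case of Bombieri's principle that we need directly, by a device of Tur\'an--Kubilius type such as is used in \cite{Ka}. In view of Ford's examples \cite{Fo}, we do not expect this approach to reach all $\eta>0$ from a fixed $\vartheta<1$.

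\section{Preliminary estimates}

Throughout, $N$ is large, $L:=\log N$, and $p,p',q$ denote primes. Arithmetic functions vanish at non-integral arguments. We put $\theta(n):=\log n$ if $n$ is prime and $\theta(n):=0$ otherwise. For a set $\HH=\{h_1,\dots,h_k\}$ of $k$ integers occupying $\nu_p$ residue classes modulo $p$, let
\[
\Sing(\HH):=\prod_p\Bigl(1-\frac{\nu_p}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-k},\qquad
\Delta(\HH):=\prod_{p\mid\prod_{i<j}(h_j-h_i)}\Bigl(1+\frac1p\Bigr).
\]
The set is admissible if $\nu_p<p$ for all $p$, and then $\Sing(\HH)\gg_k1$. For $h\ne0$ we write $\Sing(h)$ and $\Delta(h)$ when $\HH=\{0,h\}$. We have $\Sing(h)\ll\Delta(h)$ and, by \cite{Ga},
\begin{equation}\label{gal}
\sum_{1\le h\le H}\Sing(h)\sim H .
\end{equation}
For $k\ge2$ and $C>0$ we have $\Delta(\HH)^C\le\sum_{i<j}\Delta(h_j-h_i)^{Ck^2}$, and every fixed power of $\Delta(h)$ is bounded on average. Hence for $H\ge1$
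\begin{equation}\label{avg}
\sum_{\substack{0\in\HH\subset[0,H]\\|\HH|=k}}\Delta(\HH)^C\ll_{k,C}H^{k-1},\qquad
\sum_{\substack{\HH\subset[0,H]\\|\HH|=k}}\Delta(\HH)^C\ll_{k,C}H^{k}.
\end{equation}
From \cite[Lemma 2.1]{GY} we take the formula
\begin{equation}\label{GY}
\sum_{\substack{d\le D\\(d,b)=1}}\frac{\mu(d)}{\phi(d)}\log\frac Dd=\Sing(b)+O\bigl(e^{-c\sqrt{\log D}}\bigr)\qquad(0<|b|\le D^2).
\end{equation}

Our upper bounds come from the following special case of the theorem of Nair and Tenenbaum \cite{NT}, in the form uniform in the discriminant due to Henriot \cite[Theorem 5 and its corollaries]{He}.

\begin{lemma}\label{L1}
Given $k\ge2$ and $B\ge1$ there is a $C=C(k,B)$ with the following property. Let $\HH=\{h_1,\dots,h_k\}\subset[-L^2,L^2]$ have $k$ elements, and let $g_i(n)=\prod_{p\mid n}g_i(p)$ with $0\le g_i(p)\le B$. Then for $N\ge C$,
\[
\sum_{N<n\le2N}\prod_{i=1}^kg_i(n+h_i)\le C\Delta(\HH)^CN\prod_{i=1}^k\exp\Bigl(\sum_{p\le N}\frac{g_i(p)-1}p\Bigr).
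\]
\end{lemma}

Smoothed divisor sums will be majorized by means of
\[
\rho_{r,t}(n):=\prod_{\substack{p\mid n\\p\le r}}\min\Bigl(2,(1+|t|)\frac{\log p}{\log r}\Bigr)\qquad(3\le r\le N,\ t\in\R).
\]
For $p\le r$ we have $|1-p^{-(1+it)/\log r}|\le\rho_{r,t}(p)$. Splitting at $p=r^{1/(1+|t|)}$ and using Mertens' estimates, we find that $\sum_{p\le r}\rho_{r,t}(p)^a/p\le16\log(1+|t|)+O(1)$ for $1\le a\le4$. Therefore
\begin{equation}\label{rho}
\exp\Bigl(\sum_{p\le N}\frac{\rho_{r,t}(p)^a-1}p\Bigr)\ll\frac{(1+|t|)^{16}}{\log r}\qquad(1\le a\le4).
\end{equation}

Next we decompose the von Mangoldt function. Fix once and for all a real $G\in C_c^\infty(\R)$ with $G(u)=1-u$ for $0\le u\le\frac12$ and $G(u)=0$ for $u\ge1$. By Fourier inversion,
\[
G(u)=\int_\R e^{-(1+it)u}\gamma(t)\,dt
\]
for a Schwartz function $\gamma$. Put $\Phi_r(v):=0$ for $0<v<1$ and
\[
\Phi_r(v):=\log\frac vr+G\Bigl(\frac{\log v}{\log r}\Bigr)\log r\qquad(v\ge1).
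\]
The function $\Phi_r$ is smooth, vanishes for $v\le\sqrt r$, and satisfies $v\Phi_r'(v)\ll1$. Taylor's formula gives
\begin{equation}\label{taylor}
\Phi_r(v)=\int_{1/2}^1G''(u)\max\Bigl(0,\log\frac v{r^u}\Bigr)du,\qquad\int_{1/2}^1G''(u)\,du=1 .
\end{equation}
Define
\[
T_r(n):=\sum_{dm=n}\mu(d)\Phi_r(m),\qquad
M_r(n):=\log r\sum_{dm=n}\mu(d)\,G\Bigl(\frac{\log m}{\log r}\Bigr).
\]

\begin{lemma}\label{L2}
Let $3\le r\le N$.
\begin{itemize}
\item[(i)] For $n>1$ we have $\Lambda(n)=T_r(n)-M_r(n)$.
\item[(ii)] If $q>r$, $q\mid n$ and $q^2\nmid n$, then $M_r(n/q)=-M_r(n)$.
\item[(iii)] For all $n$ we have $|M_r(n)|\le\log r\int_\R|\gamma(t)|\rho_{r,t}(n)\,dt$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\sum_{dm=n}\mu(d)\log(m/r)=\Lambda(n)$ for $n>1$. Only $m\le r$ contribute to $M_r(n)$, so in (ii) the prime $q$ always divides $d$, and removing it changes the sign of $\mu(d)$.

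For (iii), restrict $m$ to have no prime factor above $r$ and insert the Fourier representation of $G$. This gives $M_r(n)=\log r\int\gamma(t)b_t(n)\,dt$, where $b_t$ is multiplicative and, with $z=(1+it)/\log r$,
\[
b_t(p^a)=-p^{-(a-1)z}(1-p^{-z})\quad(p\le r),\qquad b_t(p^a)=\mu(p^a)\quad(p>r).
\]
Thus $|b_t(n)|\le\rho_{r,t}(n)$.
\end{proof}

\section{From primes to products of two primes}

In this section and the next we assume \eqref{EH} for all $\vartheta<1$. Fix an integer $K\ge2$ and let $N$ be large in terms of $K$. The symbol $o(1)$ refers to $N\to\infty$ with $K$ fixed, and is uniform for $|h|\le L^2$. Unless we say otherwise, $C$ and all implied constants are absolute. In particular they do not depend on $K$.

Define
\[
y_1:=N^{1/4},\qquad r_j:=y_j^{\exp(-K)},\qquad y_{j+1}:=r_j^{1/4}\qquad(1\le j\le K),
\]
and let $\QQ_j$ be the set of primes in $(r_j,y_j]$. All the $r_j$ and $y_j$ are fixed positive powers of $N$, and
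\begin{equation}\label{mert}
\sum_{q\in\QQ_j}\frac1q=K+o(1).
\end{equation}
Put $f_0:=\theta$ and
\begin{equation}
f_j(n):=\frac1K\sum_{q\in\QQ_j}\theta\Bigl(\frac nq\Bigr)\quad(1\le j\le K),\qquad F:=\frac1K\sum_{j=1}^Kf_j .
\end{equation}
An integer in $(N/2,3N]$ has at most one representation $qp$ with $q\le N^{1/4}$. From this and the prime number theorem,
\begin{equation}\label{F}
0\le F(n)\le\frac{2L}{K^2}\quad(N/2<n\le3N),\qquad\frac1N\sum_{N<n\le2N}F(n)=1+o(1).
\end{equation}
We write
\[
\langle f,g\rangle_h:=\frac1N\sum_{N<n\le2N}f(n)g(n+h).
\]
If $f,g\ll L$, a shift of the variable shows that
\begin{equation}\label{sym}
\langle f,g\rangle_h=\langle g,f\rangle_{-h}+o(1).
\end{equation}

\begin{proposition}\label{P1}
For $0<|h|\le L^2$ we have
\begin{align}
\langle\theta,\theta\rangle_h&=\langle F,F\rangle_h+O\bigl(K^{-1/2}\Delta(h)^C\bigr),\label{transfer}\\
\langle\theta,\theta\rangle_h&\le2\Sing(h)+O\bigl(K^{-1/2}\Delta(h)^C\bigr).\label{upper}
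\end{align}
\end{proposition}

The hypothesis \eqref{EH} is used only in the following lemma.

\begin{lemma}\label{L3}
Let $1\le i\le K$ and $0<|h|\le L^2$. Let $\mathcal S$ be either $\{1\}$ or $\QQ_i$, and let $\mathcal S'$ be either $\{1\}$ or $\QQ_j$ with $i<j\le K$. Then
\[
\sum_{s\in\mathcal S}\sum_{s'\in\mathcal S'}\sum_{N<n\le2N}T_{r_i}\Bigl(\frac ns\Bigr)\theta\Bigl(\frac{n+h}{s'}\Bigr)
=N\Sing(h)\sum_{s\in\mathcal S}\sum_{s'\in\mathcal S'}\frac1{ss'}+o(N).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. Write $r=r_i=N^\delta$. The numbers $s$, $s'$, $h$ are pairwise coprime, and $s'\le r^{1/4}$. The sum over $n$ equals
\begin{equation}\label{open}
\sum_{d\le2N/(s\sqrt r)}\mu(d)\sum_{\substack{N<s'p-h\le2N\\ s'p\equiv h\ (\mathrm{mod}\ sd)}}\Phi_r\Bigl(\frac{s'p-h}{sd}\Bigr)\log p .
\end{equation}
The inner sum is empty if $(d,s'h)>1$. Indeed, a common prime factor of $d$ and $s'h$ would divide both $h$ and $s'p$, whereas all prime factors of $s'p$ exceed $|h|$.

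For the remaining $d$, the prime $p$ runs over a reduced class modulo $sd$. Put $X_t=(t+h)/s'$. For $N\le t\le2N$ the function $\Phi_r(t/(sd))$ is $O(L)$ and its derivative is $O(1/t)$. By partial summation the inner sum in \eqref{open} is
\begin{multline*}
\frac1{s'\phi(sd)}\int_N^{2N}\Phi_r\Bigl(\frac t{sd}\Bigr)dt\\
+O\Bigl(LE(X_N,sd)+LE(X_{2N},sd)+\int_N^{2N}E(X_t,sd)\frac{dt}t\Bigr).
\end{multline*}
Here $X_t\ge\frac12N^{1-\delta/4}$, so that
\[
sd\le2N^{1-\delta/2}\le X_t^{1-\delta/4}.
\]
For a given $s'$, each modulus arises from at most $L$ pairs $(s,d)$. By \eqref{EH} with $A=3$ the error terms therefore contribute $\ll\sum_{s'}N/(s'L)=o(N)$ in all.

In the main term we replace $1/\phi(sd)$ by $1/(s\phi(d))$. This changes nothing if $s=1$. If $s$ is prime the difference is $O(s^{-2}\phi(d)^{-1})$, and the total error is $O(NL^2/r)$. The upper limit for $d$ may be dropped, because of the support of $\Phi_r$. Since $t/(sr^u)\ge N^{1/2}$ for $u\le1$, formulas \eqref{taylor} and \eqref{GY} give
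\[
\sum_{(d,s'h)=1}\frac{\mu(d)}{\phi(d)}\Phi_r\Bigl(\frac t{sd}\Bigr)=\Sing(s'h)+o(1)=\Sing(h)+o(1).
\]
In the last step we used that $\Sing(s'h)=\Sing(h)(1+O(1/s'))$ when $s'$ is prime. The lemma follows on integrating over $t$ and summing over $s$ and $s'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Put $\QQ_0=\emptyset$. For $0\le j\le K$ define $g_j(n)=\prod_{p\mid n}g_j(p)$ by taking $g_j(p)=1/K$ for $p\in\QQ_j$, $g_j(p)=0$ for all other $p\le N^{1/4}$, and $g_j(p)=1$ for $p>N^{1/4}$. Then, using \eqref{mert},
\begin{equation}\label{maj}
f_j(n)\le2Lg_j(n)\quad(N/2<n\le3N),\qquad\exp\Bigl(\sum_{p\le N}\frac{g_j(p)-1}p\Bigr)\ll\frac1L .
\end{equation}
Lemma \ref{L1} gives at once
\begin{equation}\label{crude}
\langle f_j,f_j\rangle_h\ll\Delta(h)^C\qquad(0\le j\le K).
\end{equation}

Let $1\le i\le K$, write $r=r_i$, and let $\omega_i(n)$ be the number of primes of $\QQ_i$ dividing $n$. Applying Lemma \ref{L2}(i) to $n$ and to each $n/q$, and then Lemma \ref{L2}(ii), we obtain
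\begin{equation}\label{identity}
\theta(n)+f_i(n)=T_r(n)+\frac1K\sum_{q\in\QQ_i}T_r\Bigl(\frac nq\Bigr)+\mathcal E_i(n),
\end{equation}
where
\[
\mathcal E_i(n):=M_r(n)\Bigl(\frac{\omega_i(n)}K-1\Bigr).
\]
This holds for $N<n\le2N$ unless $n$ or some $n/q$ is a proper prime power, or $q^2\mid n$ for some $q\in\QQ_i$. There are $O(N^{5/8}+N/r)$ such exceptions. All the terms of \eqref{identity} are $N^{o(1)}$ at most, so the exceptions alter the correlations below by $o(1)$.

To bound $\mathcal E_i$ we use $|v|\le e^v+e^{-v}$ with $v=(\omega_i(n)-K)/\sqrt K$. By Lemma \ref{L2}(iii),
\[
|\mathcal E_i(n)|\le\frac{\log r}{\sqrt K}\sum_{\pm}e^{\mp\sqrt K}\int_\R|\gamma(t)|\,\rho_{r,t}(n)e^{\pm\omega_i(n)/\sqrt K}\,dt .
\]
The primes of $\QQ_i$ exceed $r$. Hence the function $\rho_{r,t}(n)e^{\pm\omega_i(n)/\sqrt K}$ is of the kind allowed in Lemma \ref{L1} with $B=3$. The primes up to $r$ contribute to its exponential factor as in \eqref{rho}, and those of $\QQ_i$ contribute
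\[
\exp\Bigl(\sum_{q\in\QQ_i}\frac{e^{\pm1/\sqrt K}-1}q\Bigr)=\exp\bigl(\pm\sqrt K+O(1)\bigr).
\]
Together with \eqref{maj}, Lemma \ref{L1} therefore yields
\begin{equation}\label{small}
\langle|\mathcal E_i|,f_j\rangle_h\ll\frac{\Delta(h)^C}{\sqrt K}\int_\R|\gamma(t)|(1+|t|)^{16}dt\ll\frac{\Delta(h)^C}{\sqrt K}\qquad(0\le j\le K).
\end{equation}

For the rest of the proof let $\approx$ denote equality up to $O(K^{-1/2}\Delta(h)^C)$. From \eqref{identity}, \eqref{small}, Lemma \ref{L3} and \eqref{mert} we get
\begin{equation}\label{key}
\langle\theta,f_j\rangle_h+\langle f_i,f_j\rangle_h\approx2\Sing(h)\qquad(1\le i\le K;\ j=0\text{ or }i<j\le K).
\end{equation}
The case $j=0$ implies \eqref{upper}, since $f_i\ge0$. Applied with $-h$ in place of $h$ and combined with \eqref{sym}, it also gives
\[
\langle\theta,\theta\rangle_h+\langle\theta,f_j\rangle_h\approx2\Sing(h)\qquad(1\le j\le K).
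\]
Subtracting this from \eqref{key}, we find that
\[
\langle f_i,f_j\rangle_h\approx\langle\theta,\theta\rangle_h\qquad(1\le i<j\le K).
\]
By \eqref{sym} the same holds for $1\le j<i\le K$. Now average over all $K^2$ pairs $(i,j)$. By \eqref{crude} the pairs with $i=j$ cause an error $O(\Delta(h)^C/K)$, and \eqref{transfer} follows.
\end{proof}

\section{Proof of Theorem 1; Theorem 3}

We compare gaps with pairs of primes which need not be consecutive. For $\eta>0$ let
\begin{align*}
D_N(\eta)&:=\frac LN\#\{N<p_n\le2N\,;\ p_{n+1}-p_n\le\eta L\},\\
\Pi_N(\eta)&:=\frac LN\#\{(p,p')\,;\ N<p\le2N,\ 0<p'-p\le\eta L\}.
\end{align*}
A pair which is not consecutive gives a prime triple $n,n+a,n+b$ with $0<a<b\le\eta L$. By Lemma \ref{L1}, applied with $k=3$ and all three functions equal to $g_0$, and by \eqref{avg}, there are $O(\eta^2N/L)$ such triples. Hence
\begin{equation}\label{triples}
0\le\Pi_N(\eta)-D_N(\eta)\le C\eta^2
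\end{equation}
for large $N$. The Poisson model predicts that $\Pi_N(\eta)\to\eta$. We show that any deviation from this has a positive definite density.

\begin{theorem}\label{T3}
Assume the Elliott--Halberstam conjecture. Every sequence of values $N\to\infty$ has a subsequence along which
\begin{equation}\label{paircorr}
\Pi_N(\eta)\longrightarrow\int_0^\eta\Bigl(1+\int_\R\cos(\xi t)\,d\sigma(\xi)\Bigr)dt\qquad\text{for all }\eta>0,
\end{equation}
where $\sigma$ is a non-negative measure, depending on the subsequence, with $\sigma(\R)\le1$.
\end{theorem}

\begin{proof}
Let $m_N$ be the measure on $\R$ which puts mass $\langle\theta,\theta\rangle_h/L$ at $h/L$ for each integer $0<|h|\le L^2$. It does not depend on $K$. Sum \eqref{upper} over $h$ with the help of \eqref{gal} and \eqref{avg}, and let first $N$ and then $K$ tend to infinity. This shows that $\limsup m_N(I)\le2|I|$ for every bounded interval $I$.

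By Helly's theorem $m_N$ converges vaguely along a subsequence. The limit has the form $(1+c(t))\,dt$ with $c$ real and $|c(t)|\le1$, and $c$ is even by \eqref{sym}. Since $\Pi_N(\eta)=(1+o(1))m_N((0,\eta])$, we have
\[
\Pi_N(\eta)\longrightarrow\int_0^\eta(1+c(t))\,dt
\]
along this subsequence.

Let $\psi\in C_c^\infty(\R)$ be real, and put $\Psi(t)=\int\psi(u)\psi(u+t)\,du$. We start from
\begin{equation}\label{square}
0\le\frac1N\sum_{N<n\le2N}\Bigl(\frac1L\sum_{a\in\mathbb Z}\psi\Bigl(\frac aL\Bigr)\bigl(F(n+a)-1\bigr)\Bigr)^2 .
\end{equation}
By \eqref{F} the right-hand side equals
\[
\frac1{L^2}\sum_{a,b}\psi\Bigl(\frac aL\Bigr)\psi\Bigl(\frac bL\Bigr)\langle F,F\rangle_{b-a}-\int\Psi(t)\,dt+o(1).
\]
Also $\langle F,F\rangle_0\ll L/K^2$ by \eqref{F}, so the terms with $a=b$ contribute only $O_\psi(K^{-2})$. This is what we gain by passing from $\theta$ to $F$. By \eqref{transfer} and \eqref{avg}, the terms with $a\ne b$ contribute
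\[
\frac1L\sum_{h\ne0}\langle\theta,\theta\rangle_h\cdot\frac1L\sum_a\psi\Bigl(\frac aL\Bigr)\psi\Bigl(\frac{a+h}L\Bigr)+O_\psi(K^{-1/2}).
\]
The normalized sum over $a$ is $\Psi(h/L)+O_\psi(1/L)$, and it vanishes unless $h\ll_\psi L$. Thus \eqref{square} becomes
\[
0\le\int\Psi\,dm_N-\int\Psi(t)\,dt+O_\psi(K^{-1/2})+o(1).
\]
Let $N\to\infty$ along the subsequence, and then let $K\to\infty$. We obtain
\[
\iint\psi(u)\psi(v)\,c(v-u)\,du\,dv=\int\Psi(t)c(t)\,dt\ge0 .
\]
As $c$ is real and even, the corresponding Hermitian inequality holds for complex $\psi$. So $c$ is a bounded function of positive type. By Bochner's theorem for such functions (see \cite[\S\S3.3, 4.2]{Fol}), $c$ agrees almost everywhere with the Fourier transform of a non-negative measure $\sigma$ of total mass $\|c\|_\infty\le1$. Taking real parts gives \eqref{paircorr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
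The limit in \eqref{paircorr} equals
\begin{equation}\label{sinc}
\eta\Bigl(1+\int_\R\frac{\sin\xi\eta}{\xi\eta}\,d\sigma(\xi)\Bigr).
\end{equation}
The function $(\sin u)/u$ has maximum $1$ and minimum $-0.217\ldots$, so \eqref{sinc} lies between $0.78\eta$ and $2\eta$. Since Theorem \ref{T3} applies to every sequence of $N$, it follows from \eqref{triples} that
\[
0.78\eta-C\eta^2\le\liminf_{N\to\infty}D_N(\eta)\le\limsup_{N\to\infty}D_N(\eta)\le2\eta .
\]
For $N<p_n\le2N$ we have $\eta L\le\eta\log p_n\le\eta'L$ if $\eta'>\eta$ is fixed and $N$ is large. Sum over $N=x/2,\dots,x/2^J$ and bound the primes below $x/2^J$ trivially. Letting $x\to\infty$, then $J\to\infty$ and $\eta'\to\eta$, we get the same inequalities for $P(x,\eta)$. This proves \eqref{main2}. The estimate \eqref{main} follows because $P(x,\eta)$ is non-decreasing in $\eta$.
\end{proof}

We record three further consequences.

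\begin{corollary}
Assume the Elliott--Halberstam conjecture.
\begin{itemize}
\item[(i)] Suppose that $D_N\to D$ pointwise along a sequence of $N$. Then $D(\eta)\sim\kappa\eta$ as $\eta\to0$, where $1\le\kappa\le2$. If $\kappa=1$, then $\Pi_N(\eta)\to\eta$ along that sequence for every $\eta>0$.
\item[(ii)] Let $\tau>1$. For fixed $0<\eta\le\eta_0(\tau)$ and large $N$ we have $D_N(\tau\eta)-D_N(\eta)\asymp_\tau\eta$.
\item[(iii)] For every fixed $\lambda>0$,
\[
\liminf_{N\to\infty}\frac1N\sum_{N<n\le2N}\bigl(\pi(n+\lambda L)-\pi(n)-\lambda\bigr)^2\ge\lambda ,
\]
which is the value predicted by the Poisson model.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Pass to any subsequence on which \eqref{paircorr} holds. By \eqref{triples}, \eqref{sinc} and dominated convergence, $D(\eta)/\eta\to1+\sigma(\R)$. If this limit is $1$, then $\sigma=0$ for every such subsequence.

(ii) The function $u\mapsto(\tau-1)^{-1}\int_1^\tau\cos(ut)\,dt$ is continuous, exceeds $-1$ everywhere, and tends to $0$ at infinity. Its infimum therefore exceeds $-1$. By \eqref{paircorr} we get $\Pi_N(\tau\eta)-\Pi_N(\eta)\asymp_\tau\eta$ for large $N$, and \eqref{triples} completes the proof.

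(iii) A pair $p<p'$ lies in $\max(0,\lambda L-(p'-p))+O(1)$ of the intervals $(n,n+\lambda L]$. Expanding the square and using the prime number theorem, we find that the mean square is $\lambda+2\int_0^\lambda(\Pi_N(u)-u)\,du+o(1)$. Along any subsequence on which \eqref{paircorr} holds, the integral tends to $\int\xi^{-2}(1-\cos\xi\lambda)\,d\sigma(\xi)\ge0$.
\end{proof}

\section{Unconditional results}

We now prove Theorem \ref{T2}. Let $k=50$. For a function $V$ on $(0,\infty)^k$ put $V^{(i)}:=\int_0^\infty V\,dt_i$. The inequality $M_{50,1/25}>4.0043$ of \cite[Theorem 3.13]{Po} provides a real square-integrable $V$, supported in $t_1+\dots+t_k\le\frac{26}{25}$, with
\[
\sum_{i=1}^k\int_{\sum_{j\ne i}t_j\le24/25}\bigl(V^{(i)}\bigr)^2>4\int V^2 .
\]
Replace $V(t)$ by $V(4t)$, which removes the factor $4$. Then approximate $V$ and the truncations of the $V^{(i)}$ in $L^2$. We obtain real functions $V\in C_c^\infty((0,\infty)^k)$ and $W_i\in C_c^\infty((0,\infty)^{k-1})$, with supports contained in $\sum_jt_j<\frac{13}{50}$ and $\sum_{j\ne i}t_j<\frac{12}{50}$ respectively, such that
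\begin{equation}\label{Xi}
\Xi:=\sum_{i=1}^k\int\bigl(2V^{(i)}W_i-W_i^2\bigr)-\int V^2>0 .
\end{equation}
These functions are now fixed, and constants may depend on them.

Let $\HH=\{h_1<\dots<h_k\}\subset[0,L]$ be admissible. For $I\subset\{1,\dots,k\}$ and a real $U\in C_c^\infty((0,\infty)^I)$ define
\[
\widetilde U(u):=\int_{t_j\ge u_j\ (j\in I)}U(t)\,dt,\qquad
\lambda_U(n):=\sum_{\substack{d_j\mid n+h_j\\(j\in I)}}\widetilde U\Bigl(\Bigl(\frac{\log d_j}L\Bigr)_{j\in I}\Bigr)\prod_{j\in I}\mu(d_j).
\]
On $[0,\infty)^I$ the function $\widetilde U$ agrees with a member of $C_c^\infty(\R^I)$. So on that set
\begin{equation}\label{fourier}
\widetilde U(u)=\int_{\R^I}\gamma_U(\xi)\prod_{j\in I}e^{-(1+i\xi_j)u_j}\,d\xi
\end{equation}
with a Schwartz function $\gamma_U$. We need the asymptotic formulas of \cite{Po} uniformly in $\HH$, and we follow the method used there.

\begin{proposition}\label{P2}
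Let $U,U'\in C_c^\infty((0,\infty)^I)$ be fixed, real, and supported in $\sum t_j\le a$ and $\sum t_j\le a'$ respectively. Then, uniformly for admissible $\HH\subset[0,L]$ with $k$ elements,
\begin{equation}\label{asym}
\sum_n\lambda_U(n)\lambda_{U'}(n)=\Sing(\HH)\frac N{L^k}\Bigl(\int UU'+o(1)\Bigr)
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $I=\{1,\dots,k\}$, $a+a'<1$, and $n$ runs over $(N,2N]$;
\item[(b)] $I=\{1,\dots,k\}\setminus\{i_0\}$, $a+a'<\frac12$, and $n$ runs over those integers in $(N,2N]$ for which $n+h_{i_0}$ is prime.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\iota=0$ in case (a) and $\iota=1$ in case (b). Expand both divisor sums, with variables $d_j$ and $d_j'$, and let $m\le N^{a+a'}$ be the least common multiple of all the variables. The coefficients are bounded, and each squarefree $m$ arises at most $4^{k\omega(m)}$ times.

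The divisibility conditions are either inconsistent or confine $n$ to one class modulo $m$. In case (a) this class contains $N/m+O(1)$ of our integers. In case (b) it contributes nothing unless the class of $n+h_{i_0}$ is reduced, and then its expected contribution is $X/\phi(m)$, where $X=\int_N^{2N}dt/\log(t+h_{i_0})\sim N/L$. The errors total $O(NL^{-k-1})$. In case (b) this follows from the Bombieri--Vinogradov theorem, the factor $4^{k\omega(m)}$ being removed by Cauchy's inequality and the trivial bound $O(N/\phi(m))$.

Put $z_j=(1+i\xi_j)/L$ and $z_j'=(1+i\xi_j')/L$. By \eqref{fourier} the main term is $N$ or $X$ times
\[
\iint\gamma_U(\xi)\gamma_{U'}(\xi')\prod_pA_p\,d\xi\,d\xi',
\]
where
\[
A_p=1+\frac1{p-\iota}\sum_{\mathcal C}\Bigl(\prod_{j\in\mathcal C}(1-p^{-z_j})(1-p^{-z_j'})-1\Bigr).
\]
Here $\mathcal C$ runs over the classes into which $\{1,\dots,k\}$ is divided by congruence of the $h_j$ modulo $p$, the class of $i_0$ being omitted in case (b). Since $A_p=1+O(p^{-1-1/L})$, the product is $O(L^{O(1)})$. We may therefore restrict to $|\xi_j|,|\xi_j'|\le L^{1/2}$, with an error smaller than any fixed power of $1/L$.

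In this range we compare $A_p$ with
\[
Z_p=\prod_{j\in I}\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}} .
\]
For $p>L$ all classes are singletons, and $A_p/Z_p=1+O(p^{-2})$. For $p\le L$ we have
\[
A_p=\frac{p-\nu_p}{p-\iota}+O\Bigl(\frac{\log p}{pL^{1/2}}\Bigr),\qquad
Z_p=\Bigl(1-\frac1p\Bigr)^{k-\iota}+O\Bigl(\frac{\log p}{pL^{1/2}}\Bigr).
\]
Both main terms are $\gg1$, by admissibility, and their ratio is the factor of $\Sing(\HH)$ at $p$. Hence
\begin{align*}
\prod_pA_p&=(1+o(1))\Sing(\HH)\prod_{j\in I}\frac{\zeta(1+z_j+z_j')}{\zeta(1+z_j)\zeta(1+z_j')}\\
&=(1+o(1))\frac{\Sing(\HH)}{L^{k-\iota}}\prod_{j\in I}\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'} .
\end{align*}
By the rapid decay of $\gamma_U$ and $\gamma_{U'}$ we may discard the $o(1)$ and extend the integration to the whole space, within the error allowed in \eqref{asym}. Differentiating \eqref{fourier} gives
\[
U(t)=\int\gamma_U(\xi)\prod_{j\in I}(1+i\xi_j)e^{-(1+i\xi_j)t_j}\,d\xi .
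\]
Multiplying by the same formula for $U'$ and integrating over $(0,\infty)^I$ identifies the remaining integral as $\int UU'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $246\le h\le L$. For an admissible $k$-tuple $\HH\subset[0,h]$ put $w_\HH(n):=\lambda_V(n)^2$. If $n>N$ and $n+h_i$ is prime, then $\lambda_V(n)=\lambda_{V^{(i)}}(n)$, and so
\[
w_\HH(n)\ge2\lambda_{V^{(i)}}(n)\lambda_{W_i}(n)-\lambda_{W_i}(n)^2 .
\]
Proposition \ref{P2} and \eqref{Xi} now give
\begin{equation}\label{first}
\sum_{N<n\le2N}w_\HH(n)\bigl(\#\{i\,;\ n+h_i\text{ prime}\}-1\bigr)\ge(\Xi+o(1))\Sing(\HH)\frac N{L^k}\gg\frac N{L^k}.
\end{equation}

There are $\gg h^k$ admissible $k$-tuples in $[0,h]$. For large $h$ this holds because any $k$ multiples of $\prod_{p\le k}p$ form one. For bounded $h$ it holds because there is one of diameter $246$ \cite[Theorem 3.3]{Po}. Let $w:=\sum_\HH w_\HH$, the sum being over all these tuples. Let $\mathcal N$ be the set of $n\in(N,2N]$ for which $[n,n+h]$ contains at least two primes. Summing \eqref{first} over $\HH$ we get
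\begin{equation}\label{lower}
\sum_{n\in\mathcal N}w(n)\gg N\Bigl(\frac hL\Bigr)^k .
\end{equation}

We next bound the second moment of $w$. Only $d_j\le N$ contribute to $\lambda_V$, so \eqref{fourier} gives, as in Lemma \ref{L2}(iii),
\[
|\lambda_V(n)|\le\int|\gamma_V(\xi)|\prod_{j=1}^k\rho_{N,\xi_j}(n+h_j)\,d\xi .
\]
Apply this to the four factors of $w_\HH(n)w_{\HH'}(n)$. Since $\rho_{N,t}$ is non-decreasing in $|t|$, we may replace all $4k$ parameters by the largest of their absolute values, say $t$. Each shift in $\HH\cup\HH'$ then carries the function $\rho_{N,t}^2$ or $\rho_{N,t}^4$. By Lemma \ref{L1}, \eqref{rho} and the rapid decay of $\gamma_V$,
\[
\sum_{N<n\le2N}w_\HH(n)w_{\HH'}(n)\ll\Delta(\HH\cup\HH')^C\frac N{L^{|\HH\cup\HH'|}} .
\]
A given union arises from boundedly many pairs $\HH,\HH'$. As $h\le L$, it follows from \eqref{avg} that
\begin{equation}\label{second}
\sum_{N<n\le2N}w(n)^2\ll N\sum_{l=k}^{2k}\Bigl(\frac hL\Bigr)^l\ll N\Bigl(\frac hL\Bigr)^k .
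\end{equation}

By Cauchy's inequality, \eqref{lower} and \eqref{second} imply that $|\mathcal N|\gg N(h/L)^k$. For each $n\in\mathcal N$ the interval $[n,n+h]$ contains two consecutive primes, and a given pair serves for at most $h$ values of $n$. Therefore
\[
\#\{N<p_j\le3N\,;\ p_{j+1}-p_j\le h\}\gg\Bigl(\frac hL\Bigr)^{k-1}\frac NL .
\]
Take $N=x/3$. Using $\min(h,L)$ in place of $h$ gives \eqref{uncond}, and the choice $h=\eta L$ gives the bound for $P(x,\eta)$.
\end{proof}

After \eqref{first}, the value $k=50$ was used only to name the number $246$. So a proof of \eqref{first} for a smaller $k$, with weights of this shape and uniformly in $\HH\subset[0,L]$, would replace the exponent $49$ by $k-1$.

\end{document}
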